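# Independent Source Extractors and Condensers with Nearly Optimal Error

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct extractors and condensers for independent weak sources whose entropy requirement is linear in $\log(1/\varepsilon)$ and within one factor of $\log n$ of optimal. We obtain:

(1) An explicit two-source condenser with no error. From two $(n,k)$ sources with $k\ge C\log n$, it outputs $\Omega(k/\log n)$ bits of entropy rate $1-\eta$, for any constant $\eta>0$. The previous output length was $k^{\Omega(1)}$.

(2) An explicit three-source extractor for every min-entropy $k\ge C\log^2 n$, with $\Omega(k)$ output bits and error $2^{-\Omega(k/\log n)}$. Earlier three-source extractors for small entropy have error $2^{-k^{\Omega(1)}}$, and $2^{-O(k)}$ is the best possible.

(3) An explicit two-source condenser for min-entropy $k\ge C\log n\log(n/\varepsilon)$, with error $\varepsilon$, output length $\Omega(k)$ and entropy gap $\eta\log(n/\varepsilon)+1$.

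The main tool is an XOR lemma for correlated inputs of arbitrarily small constant entropy rate. It rests on a rank bound from web geometry, and it replaces the non-malleable extractors of earlier constructions.

## 1 Introduction

An extractor for independent sources turns a few unrelated samples of poor randomness into almost uniform bits. Its quality is measured by how many samples it needs, how much entropy each must have, and how small the error is. This paper is about the error.

**Definition 1.1.** An $(n,k)$ *source* is a random variable on $\{0,1\}^n$ that takes no value with probability above $2^{-k}$. We then say that it has *min-entropy* at least $k$, and write $H_\infty\ge k$.

**Definition 1.2.** Let $f$ map several $n$-bit strings to $w$ bits. It is an *extractor* for min-entropy $k$ with error $\varepsilon$ if its output on any independent $(n,k)$ sources is within statistical distance $\varepsilon$ of uniform. It is a *condenser* with *gap* $g$ if that output is within distance $\varepsilon$ of a $(w,w-g)$ source.

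A random function extracts from two sources as soon as $k=O(\log(n/\varepsilon))$. For any fixed number of sources this is optimal up to the constant. In cryptography $\log(1/\varepsilon)$ is the security parameter, so the dependence of $k$ on $\varepsilon$ is the price in entropy of each bit of security.

**Two-source extractors.** Chor and Goldreich [CG88] achieved exponentially small error for entropy rate above $1/2$, and Bourgain [Bou05] went slightly below that rate. Chattopadhyay and Zuckerman [CZ16] reached polylogarithmic entropy with polynomially small error. For constant error, Li lowered the entropy to $O(\log n\log\log n)$ [Li17] and then to $O(\log n)$ [Li23], using the reduction of [BDT17]. The paper [Li17] closes by asking for smaller error at small entropy.

Two recent works address that question. Doron and Goodman [DG26] obtain error $2^{-n^{\Omega(1)}}$ for entropy $n^{1-c}$, where $c>0$ is an absolute constant. Li [Li26] obtains the optimal error $2^{-\Omega(n)}$ for every constant entropy rate, and error close to $2^{-\sqrt n}$ for entropy $Cn/\log n$.

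**Three sources, and condensers.** At much smaller entropy, small error has been achieved by adding a source or by weakening the output. Following Rao [Rao06] and others, Li [Li15] gave a three-source extractor for $k\ge\log^Cn$ with error $2^{-k^{\Omega(1)}}$. Ben-Aroya, Cohen, Doron and Ta-Shma [BCDT19] gave a two-source condenser with gap $o(\log(1/\varepsilon))$ for $k\ge\log^C(n/\varepsilon)$.

In both results $k$ is a polynomial in the security parameter. To our knowledge, no construction with a fixed number of sources had error $2^{-k^{1-o(1)}}$ for any entropy $k\le n^{1-\Omega(1)}$.

### 1.1 Our Results

"Explicit" means computable in deterministic time polynomial in $n$, whatever the error. Our main theorem is a condenser.

**Theorem 1.3.** For every $\eta>0$ there is a constant $C$ such that, for all $n\ge2$ and $w\ge1$, there is an explicit function $\mathsf{Cond}:(\{0,1\}^n)^2\to\{0,1\}^w$ with the following property. If $X,Y$ are independent $(n,k)$ sources with $k\ge Cw\log n$, then
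$$H_\infty(\mathsf{Cond}(X,Y))\ge(1-\eta)w.$$

The case $w=1$ is the two-source extractor of [Li23], with a different proof. The theorem says that each further bit costs only $O(\log n)$ more entropy. Using the output as a seed gives an extractor.

**Theorem 1.4.** For every $\gamma>0$ there is a constant $C$ such that the following holds for all $n\ge2$, $0<\varepsilon\le1/2$ and $k'\ge C\log(n/\varepsilon)$. There is an explicit function $\mathsf{TExt}$ with at least $(1-\gamma)k'$ output bits such that
$$(\mathsf{TExt}(X,Y,Z),X,Y)\approx_\varepsilon(U,X,Y)$$
for all independent $n$-bit sources with $H_\infty(X),H_\infty(Y)\ge C\log n\log(n/\varepsilon)$ and $H_\infty(Z)\ge k'$.

In particular, three sources of min-entropy $k\ge C'\log^2n$ suffice for error $2^{-\Omega(k/\log n)}$. With two sources we can still output a constant fraction of the entropy, with a small gap.

**Theorem 1.5.** For every $\eta>0$ there is a constant $C$ such that the following holds for all $n\ge2$, $0<\varepsilon\le1/2$ and $k\ge C\log n\log(n/\varepsilon)$. There is an explicit two-source condenser for min-entropy $k$ with $\lfloor k/8\rfloor$ output bits, error $\varepsilon$ and gap $\eta\log(n/\varepsilon)+1$.

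These results fall short of the probabilistic bound in two ways. A factor of $\log n$ remains. Also, with only two sources we obtain a condenser with this error, and not an extractor.

### 1.2 Overview of the Constructions and Techniques

Constructions that follow [CZ16] turn two sources into polynomially many *votes*, most of which are nearly $t$-wise independent. They then apply a resilient function such as majority [Vio14, CS16, BDT17]. Applying $w$ resilient functions in parallel gives a condenser, as in [BCDT19].

For this one needs $t\ge w$, and independence up to error $2^{-w}$. The non-malleable extractors that supply the independence spend at least $\log(1/\varepsilon)$ bits of entropy on each of the $t$ votes. The cost is therefore at least $w^2$.

**Independence on average.** We do not prove $t$-wise independence. Suppose there are $q=\mathrm{poly}(n)$ votes. The event that $w$ majorities take prescribed values lies below a polynomial of degree $O(w)$. Relative to the constant term, the coefficient of a set $J$ of votes in this polynomial is about $q^{-|J|/2}$. So it is enough to prove
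$$\sum_{|J|\le t}q^{-0.4|J|}\,\mathrm{bias}(J)\le1+o(1).$$

We encode each source with the Parvaresh–Vardy code, and let vote $a$ be $g_a(x_a,y_a)$, a function of the two symbols in position $a$. The symbols have $O(\log n)$ bits. The expansion theorem of [GUV09] shows that few sets $J$ carry almost no entropy. The remaining sets are blockwise dense, as in lifting theorems [GLMWZ16], but only at a small constant rate.

**An XOR lemma at low rate.** At such a rate the usual XOR lemmas are false. For example, the symbols may come in identical pairs, and then equal functions $g_a$ cancel. We therefore give every position its own curve $\varphi_a$, and let $g_a$ be an inner product of $\varphi_a(x_a)$ and $\varphi_a(y_a)$.

By the polynomial Freiman–Ruzsa theorem, it suffices to show that a dense distribution on a product of these curves cannot concentrate on a subspace. This route to small bias goes back to Ben-Sasson and Ron-Zewi [BR15], and is also taken in [DG26, Li26].

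What is new is the statement about products of arbitrarily many curves. We pass to varieties using Bézout's inequality, in the spirit of Dvir and Lovett [DL12]. A subspace then gives many identities $\sum_i f_i(z_i)=\text{const}$ on a variety. In web geometry these are called *abelian relations*. A classical argument of Bol and Chern (see [PP15]) shows that they are few, unless some coordinates are functions of one another. We adapt that argument to positive characteristic. Dependent coordinates come in groups of bounded size, and a search among polynomially many families of curves handles all such groups at once.

**Organization.** Section 2 lists the results we use. Section 3 constructs the curves, and Section 4 proves the XOR lemma. Section 5 proves Theorem 1.3, and Section 6 proves Theorems 1.4 and 1.5. Section 7 lists open problems.

## 2 Preliminaries

Logarithms are to base 2. We write $U$ for an independent uniform string and $\approx_\varepsilon$ for statistical distance at most $\varepsilon$. For a prime $p$, let $\psi(z)=e^{2\pi iz/p}$ on $\mathbb F_p$, and let $\mathbb K$ be the algebraic closure of $\mathbb F_p$.

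### 2.1 Dense measures

**Definition 2.1.** Let $\mathbb F$ be a field of size $Q$. A function $\mu:\mathbb F^J\to\mathbb C$ is *$\delta$-dense* if, for all $I\subseteq J$ and $z\in\mathbb F^I$,
$$\sum_{u:\,u_I=z}|\mu(u)|\le Q^{-\delta|I|}.$$
The case $I=\emptyset$ says that the total mass is at most 1.

### 2.2 Prerequisites from previous work

**Theorem 2.2 ([GUV09]).** For every $\gamma>0$ there is $C_0\ge1$ such that the following holds when $k\ge C_0\log(n/\varepsilon)$. There is an explicit function $\mathsf{Ext}$, with seed length $\lceil C_0\log(n/\varepsilon)\rceil$ and at least $(1-\gamma)k$ output bits, such that $(\mathsf{Ext}(X,S),S)\approx_\varepsilon(U,S)$ for every $(n,k)$ source $X$ and an independent uniform seed $S$.

**Theorem 2.3 ([GUV09]).** Let $\mathbb F_q$ have fixed characteristic, and let $n,h,m$ be positive integers. There is an explicit encoding $x\mapsto(x_a)_{a\in\mathbb F_q}$ of $\mathbb F_q^n$, with symbols $x_a\in\mathbb F_q^m$, such that every set $S$ of at most $h^m$ messages satisfies
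$$|\{(a,x_a):x\in S,\ a\in\mathbb F_q\}|\ge(q-nhm)|S|.$$

**Corollary 2.4.** Let $L_a\subseteq\mathbb F_q^m$ be lists with $\sum_a|L_a|<nhm\cdot h^m$. Then fewer than $h^m$ messages have $x_a\in L_a$ in $2nhm$ or more positions.

*Proof.* Take $h^m$ such messages. At most $(q-2nhm)h^m$ of their pairs $(a,x_a)$ lie outside the lists. So at least $nhm\cdot h^m$ lie inside, a contradiction. ∎

**Theorem 2.5.** For every prime $p$ there is $C_p$ with the following property. Let $\mu$ be a symmetric probability measure on $\mathbb F_p^N$, let $K\ge2$, and suppose $\|\mu*\mu\|_2\ge\|\mu\|_2/K$. Then some affine subspace $W$ has
$$|W|\le K^{C_p}\|\mu\|_2^{-2}\qquad\text{and}\qquad\mu(W)\ge K^{-C_p}.$$

This combines two results. The weighted Balog–Szemerédi–Gowers lemma of Bourgain and Gamburd [Tao15, §1.4] gives the conclusion for a translate of a set $H$ with $|H+H|\le K^{O(1)}|H|$. By [GGMT24], such a set is covered by $K^{O_p(1)}$ cosets of a subspace of size at most $|H|$.

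**Lemma 2.6 (Markov–Stieltjes; see [Sze75, §3.41]).** For every $\zeta>0$ there is a real polynomial $P$ with $P(z)\ge\mathbf 1[z\ge0]$ on all of $\mathbb R$, whose mean under the standard Gaussian is less than $1/2+\zeta$.

### 2.3 Algebraic geometry

The *degree* of a closed subset of $\mathbb K^M$ is the sum of the degrees of its irreducible components. Parts (a) and (b) below are standard consequences of Bézout's theorem (see [Hei83]), and part (c) is from [Cha89].

**Fact 2.7.**

(a) A subset of $\mathbb K^M$ defined by polynomials of degree at most $\Delta$ has degree at most $\Delta^M$. Taking the closure of a linear projection does not increase the degree. A proper closed set of degree $e$ lies in a hypersurface of degree at most $e$.

(b) If $V$ is irreducible and the coordinates $z_B$ form a transcendence basis of $\mathbb K(V)$, then $[\mathbb K(V):\mathbb K(z_B)]\le\deg V$.

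(c) If $V$ is irreducible of dimension $\rho$, then the polynomials of degree at most $T$ span a space of functions on $V$ of dimension at most $\deg V\cdot\binom{T+\rho}{\rho}$.

## 3 Curves Whose Products Evade Subspaces

Fix $\delta\in(0,1)$, and set
$$b=\lceil20\ln(2/\delta)\rceil,\qquad s=\lceil480b/\delta\rceil,\qquad d=10s+10,\qquad\Delta=2sd.$$
A *curve* is a tuple $f=(f_1,\dots,f_d)$ of polynomials in $\mathbb K[z]$, each of degree at most $\Delta$ and with no constant term.

### 3.1 Choosing the curves

**Definition 3.1.** Curves $f^1,\dots,f^r$ are *unrelated* if the following holds for all $\pi_1,\dots,\pi_r\in\mathbb K[\tau]$ of degree at most $\Delta$ with $\pi_i'(0)\ne0$. The vectors $c\in\mathbb K^{rd}$ for which
$$\sum_{i,e}c_{i,e}\,f^i_e(\pi_i(\tau))\ \text{ is constant modulo }\tau^{\Delta+1}$$
form a space of dimension less than $3r$.

**Lemma 3.2.** There is a constant $\Delta_1$, depending on $\delta$ but not on $p$, with the following property. For each $1\le r\le s$ there is a nonzero polynomial $G_r$ over $\mathbb F_p$, of degree at most $\Delta_1$ in the coefficients of $r$ curves, such that the curves are unrelated whenever $G_r\ne0$.

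*Proof.* Fix $\pi$ with $\pi'(0)\ne0$. Send a polynomial $f$, of degree at most $\Delta$ and with $f(0)=0$, to the coefficients of $\tau,\dots,\tau^\Delta$ in $f(\pi(\tau))$. If these all vanish, then $f$ is constant modulo $(z-\pi(0))^{\Delta+1}$, and so $f=0$. The map is therefore a linear bijection onto $\mathbb K^\Delta$.

For fixed $\pi_1,\dots,\pi_r$, this identifies tuples of curves with $rd\times\Delta$ matrices. The matrices whose left kernel has dimension at least $3r$ form a set of codimension
$$3r(\Delta-rd+3r)\ge3r\Delta/2.$$
The $\pi_i$ have only $r(\Delta+1)<3r\Delta/2$ parameters. Hence the tuples that are not unrelated lie in a proper closed set, namely the closure of the projection of the incidence variety.

The incidence variety is defined by minors and by equations $y_i\pi_i'(0)=1$ in extra variables $y_i$. These equations have integer coefficients, and their degrees and number of variables depend only on $\delta$. Fact 2.7(a) now gives $G_r$. It can be taken over $\mathbb F_p$ because the closed set is Galois invariant. ∎

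From now on $p$ is a fixed prime larger than both $\Delta^s$ and $\Delta_1$. Let $\mathbb F$ be the field of size $Q=p^\ell$, and let $A$ be an index set of size $q$. Given curves $\varphi_a$ over $\mathbb F$, for $a\in A$, and given $\omega=(a,i)\in A\times\mathbb Z_\ell$, let $f^\omega$ be $\varphi_a$ with every coefficient raised to the power $p^i$.

**Lemma 3.3.** There is a constant $C_1$ such that the following holds for $q\ge C_1$ and $Q\ge q^{C_1}$. In time $\mathrm{poly}(Q)$ one can find curves $(\varphi_a)_{a\in A}$ over $\mathbb F$ such that $f^{\omega_1},\dots,f^{\omega_r}$ are unrelated for all $r\le s$ and all distinct $\omega_1,\dots,\omega_r$.

*Proof.* Choose the coefficient vectors of the $\varphi_a$ uniformly and $s$-wise independently, from a sample space of size $Q^{sd\Delta}$.

Fix distinct $\omega_j=(a_j,i_j)$. Adding 1 to every $i_j$ raises $G_r(f^{\omega_1},\dots,f^{\omega_r})$ to the power $p$. Some cyclic gap between the $i_j$ has length at least $\ell/s$. So we may assume that $0\le i_j\le\ell-\ell/s$ for all $j$.

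The value of $G_r$ is then a polynomial of degree at most $\Delta_1Q^{1-1/s}$ in the coefficients of the $\varphi_{a_j}$. Because $\Delta_1<p$ and the $\omega_j$ are distinct, different monomials of $G_r$ remain different, so this polynomial is nonzero. By the Schwartz–Zippel lemma it vanishes with probability at most $\Delta_1Q^{-1/s}$.

There are at most $s(q\ell)^s$ tuples. For large $C_1$, some sample point makes all the values nonzero. We find one by trying every point. ∎

### 3.2 The subspace bound

Fix these curves. For $J\subseteq A$ and $u\in\mathbb F^J$, write $\varphi_J(u)=(\varphi_a(u_a))_{a\in J}\in(\mathbb F^d)^J$.

**Theorem 3.4.** Let $J\subseteq A$ be nonempty and let $M=\ell|J|$. Let $W$ be an affine $\mathbb F_p$-subspace of $(\mathbb F^d)^J$ of dimension at most $2dM/3$. Then every nonnegative $\delta$-dense $\mu$ satisfies
$$\mu\{u:\varphi_J(u)\in W\}\le p^{-\delta M/80}.$$

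*Proof.* Let $\Omega=J\times\mathbb Z_\ell$. Associate with $u\in\mathbb F^J$ the point $z(u)\in\mathbb K^\Omega$ given by $z_{(a,i)}=u_a^{p^i}$. Then $f^{(a,i)}(z_{(a,i)})$ is the coordinatewise $p^i$-th power of $\varphi_a(u_a)$.

Taking such powers is $\mathbb F_p$-linear. Hence there is a space $\mathcal R\subseteq\mathbb K^{\Omega\times[d]}$, of dimension at least $dM/3$, such that for each $c\in\mathcal R$ the polynomial
$$\sum_{\omega,e}c_{\omega,e}\,f^\omega_e(z_\omega)\tag{1}$$
takes a single value on all points $z(u)$ with $\varphi_J(u)\in W$. These equations define a closed set of degree at most $\Delta^M\le p^{M/s}$.

Let $V$ be one of its irreducible components. For $T\subseteq\Omega$, let $\mathrm{rk}(T)$ be the rank over $\mathbb K(V)$ of the differentials $dz_\omega$, $\omega\in T$.

**Claim 3.5.** Some $I\subseteq\Omega$ has $|I|\ge M/10$ and $\mathrm{rk}(I)\le M/s$.

*Proof of the claim.* Choose $I$ to maximize $|I|-s\cdot\mathrm{rk}(I)$. Comparison with $\emptyset$ gives $\mathrm{rk}(I)\le|I|/s$. Comparison with $I\cup T$ gives
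$$|T|\le s\cdot\mathrm{rk}(T)\qquad\text{for all }T\subseteq\Omega':=\Omega\setminus I.$$
So the differentials indexed by $\Omega'$ are nonzero, and each class of mutually parallel ones has at most $s$ members. By the matroid partition theorem [Edm65], $\Omega'$ is a union of $s$ independent sets.

Suppose that $|I|<M/10$. Let $\mathcal R'$ consist of the vectors of $\mathcal R$ that are supported on $\Omega'\times[d]$. Then
$$\dim\mathcal R'>dM/3-dM/10>dM/5=(2s+2)M.$$
We derive the opposite inequality in three steps.

*Local expansion.* Take a smooth point $o\in V$ at which every set of the differentials has its generic rank. Expand the coordinates as power series at $o$, and let $\mathfrak m$ be the maximal ideal. For each parallel class $\Gamma\subseteq\Omega'$, pick a member $\omega$ and put $\tau_\Gamma=z_\omega-z_\omega(o)$. Let $L_\Gamma\neq0$ be the linear part of $\tau_\Gamma$.

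Complete $\tau_\Gamma$ to a system of local coordinates. For every $\omega\in\Gamma$ we have $dz_\omega\wedge d\tau_\Gamma=0$. So the partial derivatives of $z_\omega$ in the other coordinates vanish, and those coordinates occur in $z_\omega$ only with exponents divisible by $p$. Since $p>\Delta$,
$$z_\omega\equiv\pi_\omega(\tau_\Gamma)\pmod{\mathfrak m^{\Delta+1}}$$
for a polynomial $\pi_\omega$ of degree at most $\Delta$ with $\pi_\omega'(0)\ne0$.

*Independence of powers.* We show that the forms $L_\Gamma^j$ are linearly independent when $2s\le j\le\Delta$. Fix $\Gamma$. The other linear forms split into $s$ independent sets.

If one of these sets spans $L_\Gamma$, remove from it a form that occurs in the expansion of $L_\Gamma$, and make that form a set of its own. This leaves at most $2s$ sets, none of which spans $L_\Gamma$.

For each set choose a direction on which all its forms vanish and $L_\Gamma$ does not. Add further directions on which $L_\Gamma$ is nonzero, until there are $j$. Differentiating once in each direction kills $L_{\Gamma'}^j$ for every $\Gamma'\ne\Gamma$. It does not kill $L_\Gamma^j$, because $j<p$. This proves independence.

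*Counting relations.* For $c\in\mathcal R'$, let $\alpha_{\Gamma,j}$ be the coefficient of $\tau^j$ in $\sum_{\omega\in\Gamma}\sum_ec_{\omega,e}f^\omega_e(\pi_\omega(\tau))$. Since (1) is constant on $V$,
$$\sum_\Gamma\sum_{j=1}^\Delta\alpha_{\Gamma,j}\,\tau_\Gamma^j\equiv0\pmod{\mathfrak m^{\Delta+1}}.$$
Impose $\alpha_{\Gamma,j}=0$ for all $\Gamma$ and all $1\le j<2s$. These are at most $(2s-1)M$ linear conditions on $c$.

If some $\alpha_{\Gamma,j}$ with $2s\le j\le\Delta$ were still nonzero, the least such $j$ would give $\sum_\Gamma\alpha_{\Gamma,j}L_\Gamma^j=0$, which is impossible. So they all vanish. The curves in a class are unrelated, so the restriction of $c$ to $\Gamma$ lies in a space of dimension less than $3|\Gamma|$. Altogether
$$\dim\mathcal R'\le(2s-1)M+3M=(2s+2)M,$$
a contradiction. This proves the claim. ∎

We next bound the dimension $\rho$ of the projection of $V$ to the coordinates in $I$. In characteristic $p$ this can exceed $\mathrm{rk}(I)$, but only slightly.

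Extend a transcendence basis of $\mathbb K(z_I)$, chosen among the coordinates in $I$, to a transcendence basis $z_B$ of $\mathbb K(V)$. Let $\sigma$ be the codimension of the span of $dz_B$ among all differentials. Then $\sigma$ is the dimension of the space of differentials of $\mathbb K(V)$ over $\mathbb K(z_B)$. By Fact 2.7(b),
$$p^\sigma=[\mathbb K(V):\mathbb K(V)^p\,\mathbb K(z_B)]\le\deg V\le p^{M/s}.$$
The differentials $dz_B$ satisfy only $\sigma$ independent linear relations. Therefore $\rho\le\mathrm{rk}(I)+\sigma\le2M/s$.

Let $\mathcal U=\{u\in\mathbb F^J:z(u)\in V\}$. For $T\subseteq\Omega$, consider the monomials in $z_T$ with all exponents below $p$. Let $H(T)$ be the dimension of their span as functions on $\mathcal U$. The function $H$ is monotone, and it has the following properties.

- $H(T\cup T')\le H(T)H(T')$ and $H(T)\le p^{|T|}$.
- $H$ is invariant under the shift $(a,i)\mapsto(a,i+1)$, since raising functions to the power $p$ preserves linear independence.
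- For $J'\subseteq J$, the value $H(J'\times\mathbb Z_\ell)$ is the number of distinct projections $u_{J'}$ of points of $\mathcal U$. Indeed, the monomials are then all products of powers $u_a^e$ with $a\in J'$ and $e<Q$.

By Fact 2.7(c) and $p\ge3s$,
$$H(I)\le p^{M/s}\binom{pM+\rho}{\rho}\le p^{M/s}\big(e(ps/2+1)\big)^{2M/s}\le p^{5M/s}.$$

Let $J'$ be the set of $a\in J$ for which $I$ contains at least $\ell/20$ pairs $(a,i)$. Since $|I|\ge M/10$, we have $|J'|\ge|J|/20$.

Take $b$ independent random shifts of $I$. They miss a given element of $J'\times\mathbb Z_\ell$ with probability at most $(19/20)^b\le\delta/2$. So some $b$ shifts miss at most $\delta\ell|J'|/2$ elements, and
$$H(J'\times\mathbb Z_\ell)\le p^{5bM/s+\delta\ell|J'|/2}.$$
Each projection $u_{J'}$ has mass at most $p^{-\delta\ell|J'|}$. Hence $\mu(\mathcal U)\le p^{5bM/s-\delta M/40}$.

There are at most $p^{M/s}$ components $V$, and $6b/s\le\delta/80$. Summing over the components proves the theorem. ∎

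## 4 An XOR Lemma for Dense Sources

For $a\in A$, define $g_a:\mathbb F\times\mathbb F\to\mathbb F_p$ by
$$g_a(u,v)=\mathrm{Tr}_{\mathbb F/\mathbb F_p}\langle\varphi_a(u),\varphi_a(v)\rangle.$$

**Theorem 4.1.** There is $c>0$, depending only on $\delta$, such that the following holds when $C_1$ in Lemma 3.3 is large enough. For all $J\subseteq A$, all $\lambda\in(\mathbb F_p^*)^J$ and all $\delta$-dense $\mu,\nu:\mathbb F^J\to\mathbb C$,
$$\Big|\sum_{u,v}\mu(u)\nu(v)\,\psi\Big(\sum_{a\in J}\lambda_a\,g_a(u_a,v_a)\Big)\Big|\le Q^{-c|J|}.$$

*Proof.* The case $J=\emptyset$ is trivial. Otherwise call the left side $\beta$. Identify $(\mathbb F^d)^J$ with $\mathbb F_p^N$, where $N=d\ell|J|$. The argument of $\psi$ equals $[\varphi_J(u),\varphi_J(v)]$ for a nondegenerate bilinear form $[\cdot,\cdot]$. For measures $\mu',\nu'$ on $\mathbb F_p^N$, write
$$\mathcal B(\mu',\nu')=\sum_{y,z}\mu'(y)\nu'(z)\psi([y,z]).$$

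Push $|\mu|$ forward by $\varphi_J$, and add a multiple of the uniform measure to make the total mass 1. Let $\mu_0$ be the law of the difference of two independent samples from the result, and put $\mu_{i+1}=\mu_i*\mu_i$. Define $\nu_i$ in the same way.

Applying Cauchy–Schwarz once in each variable gives
$$\beta^4\le\mathcal B(\mu_0,\nu_0),\qquad|\mathcal B(\mu_i,\nu_i)|^4\le\mathcal B(\mu_{i+1},\nu_{i+1}).\tag{2}$$

Let $\kappa=\delta/(80d)$. By Theorem 3.4, the padded measure gives mass at most $2p^{-\kappa N}$ to every affine subspace of dimension at most $2N/3$. Convolution preserves this property, so each $\mu_i$ has it too.

Put $\xi=\min(\kappa/2,1/15)/C_p$. Suppose that $\|\mu_i\|_2\ge p^{-0.3N}$ and $\|\mu_{i+1}\|_2\ge p^{-\xi N}\|\mu_i\|_2$. Then Theorem 2.5 gives an affine subspace of dimension at most $(0.6+1/15)N=2N/3$ and mass at least $p^{-\kappa N/2}$. This is impossible for large $N$, and a large $C_1$ makes $N$ large.

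So the norms $\|\mu_i\|_2$, which never increase, fall by a factor $p^{\xi N}$ at each step until they are below $p^{-0.3N}$. The same holds for the $\nu_i$. With $i=\lceil1/\xi\rceil$, Parseval's identity gives
$$\mathcal B(\mu_i,\nu_i)\le p^{N/2}\|\mu_i\|_2\|\nu_i\|_2\le p^{-N/10}.$$
By (2), the theorem holds with $c=4^{-i-1}/10$. ∎

## 5 The Two-Source Condenser

### 5.1 The construction

We may assume that $\eta<1$, and that $w\le n$, since otherwise no source meets the hypothesis of Theorem 1.3. We use the following ingredients.

- Take $\delta=1/800$. Let $p,c,C_1$ be the constants from Sections 3 and 4.
- Fix an integer $m\ge\max(40,C_1,1/c)$.
- Let $q$ be the least power of $p^{20}$ with $q\ge(C_2n)^{40}$. Here $C_2\ge4m$ is a large constant depending on $\eta$. Put $h=q^{1/20}$ and $Q=q^m$.
- Use the encoding of Theorem 2.3 on $\{0,1\}^n\subseteq\mathbb F_q^n$, and identify its symbols with elements of the field $\mathbb F$ of size $Q$.
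- Let $(g_a)$ be the functions from Section 4, with $A=\mathbb F_q$.
- Fix disjoint sets $A_1,\dots,A_w\subseteq\mathbb F_q$, each of size $D=\lfloor q/w\rfloor\ge q^{0.9}$.

On input $(x,y)$, the function $\mathsf{Cond}$ does the following.

1. Compute the votes $v_a=g_a(x_a,y_a)\in\mathbb F_p$ for all $a\in\mathbb F_q$.
2. For $i=1,\dots,w$, output 1 if at least as many votes in $A_i$ equal $1$ as equal $-1$. Output 0 otherwise.

Since $Q=\mathrm{poly}(n)$, all of this takes polynomial time, including the search for the curves.

### 5.2 The votes are independent on average

For independent sources $X,Y$ and a set $J\subseteq\mathbb F_q$, let
$$\mathrm{bias}(J)=\max_{\lambda\in(\mathbb F_p^*)^J}\Big|\mathbb E\,\psi\Big(\sum_{a\in J}\lambda_av_a\Big)\Big|.$$

**Lemma 5.1.** Let $t\ge1$, and suppose that $X$ and $Y$ have min-entropy $k\ge(2m+2)\,t\log q$. Then
$$\sum_{|J|\le t}q^{-0.4|J|}\,\mathrm{bias}(J)\le1+q^{-1/20}.$$

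*Proof.* Call a set $I$ *heavy at $x$* if $\Pr[X_I=x_I]\ge Q^{-\delta|I|}$. Let $\pi_X(I)$ be the probability that $I$ is heavy at $X$, and define $\pi_Y$ in the same way.

**Claim 5.2.** For $1\le j\le t$ we have $\sum_{|I|=j}\pi_X(I)\le2q^{j/8}$.

*Proof of the claim.* Consider any conditioning $X_I=z$ with $|I|<t$. Let $L_a$ be the set of values of $X_a$ whose conditional probability is at least $Q^{-1/40}$. Then $\sum_a|L_a|\le qQ^{1/40}\le h^m$. By Corollary 2.4, fewer than $h^m$ strings hit these lists in $2nhm$ or more positions.

Call a string *exceptional* if it does so for some conditioning. There are at most $(qQ)^th^m$ exceptional strings. So $X$ is exceptional with probability at most $q^{-t}$.

Now let $x$ be a non-exceptional string in the support of $X$, and let $I$ be a set of size $j$ that is heavy at $x$. Reveal the symbols of $x$ on $I$ in a fixed order. Call a step *surprising* if the new symbol has conditional probability below $Q^{-1/40}$.

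Because $I$ is heavy, at most $40\delta j=j/20$ steps are surprising. Given the earlier positions, there are at most $q$ choices of position for a surprising step, and at most $2nhm$ for any other step. The number of heavy sets of size $j$ at $x$ is therefore at most
$$2^jq^{j/20}(2nhm)^j=(4nm\,q^{1/10})^j\le q^{j/8}.$$
Exceptional strings add at most $q^{-t}q^j\le1$ to the expected number. ∎

Fix $J$ and $\lambda$. For each $x$, let $I(x)\subseteq J$ maximize $\Pr[X_I=x_I]\,Q^{\delta|I|}$, with ties broken by a fixed rule. Comparison with $\emptyset$ shows that $I(x)$ is heavy at $x$. Partition the support of $X$ into the cells
$$\{x:\ I(x)=I,\ x_I=z\}.$$
Partition the support of $Y$ in the same way, into cells indexed by $(I',z')$.

Consider a product of two cells, and put $J'=J\setminus(I\cup I')$. On this product, the votes in $I$ depend only on $y$, and the votes in $I'\setminus I$ depend only on $x$. So the product contributes
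$$\Pr[X_I=z]\,\Pr[Y_{I'}=z']\sum_{u,u'\in\mathbb F^{J'}}\mu(u)\nu(u')\,\psi\Big(\sum_{a\in J'}\lambda_ag_a(u_a,u'_a)\Big)$$
to the expectation. Here $\mu$ is a complex function with
$$|\mu(u)|\le\frac{\Pr[X\text{ is in the cell and }X_{J'}=u]}{\Pr[X_I=z]},$$
and $\nu$ satisfies the corresponding bound for $Y$.

For $x$ in the cell and $T\subseteq J'$, the maximality of $I(x)$ gives
$$\Pr[X_{I\cup T}=x_{I\cup T}]\le Q^{-\delta|T|}\Pr[X_I=z].$$
Hence $\mu$ is $\delta$-dense, and so is $\nu$. By Theorem 4.1, the inner sum has absolute value at most $Q^{-c|J'|}\le q^{-|J'|}$. Summing over the cells gives
$$\mathrm{bias}(J)\le\sum_{I,I'\subseteq J}\pi_X(I)\,\pi_Y(I')\,q^{-|J\setminus(I\cup I')|}.$$

The triple $(I,I',J')$ determines $J$, and $|J|\ge|I|/2+|I'|/2+|J'|$. By Claim 5.2, the sum in the lemma is therefore at most
$$\Big(1+2\sum_{j\ge1}q^{j/8-j/5}\Big)^2\,(1+q^{-1.4})^q.$$
This is at most $1+q^{-1/20}$ for large $q$. ∎

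### 5.3 The analysis

The next lemma contains Theorem 1.3. Its last part is needed only in Section 6.

**Lemma 5.3.** There is a constant $C=C(\eta)$ such that, for each $\rho\in\{0,1\}^w$, some real function $P_\rho(x,y)$ has the following properties.

(a) $P_\rho(x,y)\ge\mathbf 1[\mathsf{Cond}(x,y)=\rho]$ for all $x,y$.

(b) $\mathbb E\,P_\rho(X,Y)\le2^{-(1-\eta)w}$ for all independent sources of min-entropy at least $Cw\log n$.

(c) $P_\rho$ is a linear combination of products $f(x)f'(y)$ with $|f|,|f'|\le1$. The absolute values of the coefficients sum to at most $2^{Cw\log n}$.

*Proof.* Let $\chi:\mathbb F_p\to\{0,\pm1\}$ send $1$ to $1$, $-1$ to $-1$, and everything else to $0$. Put
$$S_i=\sqrt{p/(2D)}\sum_{a\in A_i}\chi(v_a).$$
By Lemma 2.6, choose $P$ with Gaussian mean below $2^{\eta/2-1}$, and let $r$ be its degree. Define
$$P_\rho=\prod_{i=1}^wP\big((2\rho_i-1)S_i\big).$$
Every factor is nonnegative, and is at least 1 when the $i$-th output bit is $\rho_i$. This proves (a).

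We now expand $P_\rho$ in characters of the vote vector. While computing Fourier coefficients, we treat the votes as uniform and independent. Then $S_i$ is symmetric, and its moments tend to the Gaussian moments as $D$ grows. So for large $C_2$, the constant coefficient $P_0$ of each factor lies in $[1/2,\,2^{\eta/2-1}]$.

Next consider a character whose support has size $j\ge1$, and a power $S_i^e$ with $e\le r$. Expand the power as a sum over $e$-tuples of positions. A tuple contributes to the coefficient of the character only if it contains the whole support and repeats each of its other positions. There are $O(D^{(e-j)/2})$ such tuples, so the coefficient is $O(D^{-j/2})$. The implied constants depend only on $p$ and $r$.

It follows that, for some $\theta=O_\eta(D^{-1/2})$, the coefficient of $\psi(\sum_a\lambda_av_a)$ in $P_\rho$ has absolute value at most $P_0^w\,\theta^{|\mathrm{supp}\,\lambda|}$. It is zero when the support has more than $rw$ elements. For large $C_2$ we have $p\theta\le q^{-0.4}$.

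Lemma 5.1 with $t=rw$ now gives
$$\mathbb E\,P_\rho(X,Y)\le P_0^w\sum_{|J|\le rw}(p\theta)^{|J|}\,\mathrm{bias}(J)\le2^{(\eta/2-1)w}\,(1+q^{-1/20})\le2^{-(1-\eta)w}.$$
The entropy needed is $(2m+2)\,rw\log q=O(w\log n)$. This proves (b).

Finally, the expansion has at most $(pq)^{rw}$ characters, each with a coefficient of absolute value at most 1. Splitting a character according to the symbols of $x$ on its support writes it as a sum of at most $Q^{rw}$ products. This proves (c). ∎

Parts (a) and (b) show that no output has probability above $2^{-(1-\eta)w}$. This is Theorem 1.3.

## 6 The Three-Source Extractor and the Long-Output Condenser

Both constructions use the output of $\mathsf{Cond}$ as a seed. Given $\gamma>0$ and $0<\eta\le1$, we choose parameters as follows.

- Put $\varepsilon_0=\varepsilon^2/(8n)$. Let $\mathsf{Ext}$ be the extractor from Theorem 2.2 with error $\varepsilon_0$. Its seed length $w$ is at most $5C_0\log(n/\varepsilon)$.
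- Put $\eta'=\eta/(5C_0)$. Then $\eta'w\le\eta\log(n/\varepsilon)$, and so $2^{\eta'w}\varepsilon_0\le\varepsilon/8$.
- Let $\mathsf{Cond}$ be the condenser with parameters $\eta'$ and $w$. Let $k_0=O(\log n\log(n/\varepsilon))$ be its entropy requirement, rounded up to an integer. Write $R=\mathsf{Cond}(X,Y)$.

*Proof of Theorem 1.4.* Take $\eta=1$, set up $\mathsf{Ext}$ for entropy $k'$, and define
$$\mathsf{TExt}(x,y,z)=\mathsf{Ext}(z,\mathsf{Cond}(x,y)).$$
Let $e_\rho$ be the distance of $\mathsf{Ext}(Z,\rho)$ from uniform. Its average over uniform $\rho$ is at most $\varepsilon_0$. Since $Z$ is independent of $(X,Y)$, the distance in the theorem equals
$$\sum_\rho\Pr[R=\rho]\,e_\rho\le2^{\eta'w}\varepsilon_0\le\varepsilon.\qquad∎$$

*Proof of Theorem 1.5.* We may assume that $\eta\le1$. Take $\gamma=1/2$, and set up $\mathsf{Ext}$ for entropy $k$, with $L\ge k/2$ output bits. Let $l=\lfloor k/8\rfloor$.

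Let $O_\rho(x,y)$ be the first $l$ bits of the product $\mathsf{Ext}(x,\rho)\cdot\mathsf{Ext}(y,\rho)$ in $\mathbb F_{2^L}$. The condenser outputs $O_R(X,Y)$.

Call $x$ *bad for $\rho$* if $\Pr[\mathsf{Ext}(X,\rho)=\mathsf{Ext}(x,\rho)]>2^{1-L}$, and define bad $y$ in the same way. For an independent uniform $\rho$, the source $X$ is bad with probability at most $2\varepsilon_0$.

We need a similar bound for the seed $R$. For each $\rho$, fewer than $2^{k_0}$ strings $x$ have $\Pr[\mathsf{Cond}(x,Y)=\rho]>2^{-(1-\eta')w}$. Otherwise the uniform distribution on these strings would contradict Theorem 1.3. Hence
$$\Pr[X\text{ is bad for }R]\le2^{w+k_0-k}+2^{\eta'w}\cdot2\varepsilon_0\le\varepsilon/2.$$
The same holds for $Y$. So the event $\mathcal G$ that neither source is bad for $R$ has probability at least $1-\varepsilon$.

Let $\mathcal G_\rho$ be the event that neither source is bad for the fixed seed $\rho$. For any $z\in\{0,1\}^l$, Lemma 5.3(a) gives
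$$\Pr[O_R=z,\ \mathcal G]\le\sum_\rho\mathbb E\big[P_\rho\cdot\mathbf 1[\mathcal G_\rho]\cdot\mathbf 1[O_\rho=z]\big].$$
Expand the last indicator in characters. Because $P_\rho\ge0$, Lemma 5.3(b) shows that the trivial character contributes at most $2^{-l+\eta'w}$ in total.

Every other character is a nondegenerate bilinear form in $\mathsf{Ext}(X,\rho)$ and $\mathsf{Ext}(Y,\rho)$. Once the bad inputs are removed, these two independent variables have point masses at most $2^{1-L}$. By Parseval's identity, the character has correlation at most $2^{1-L/2}$ with any function $f(x)f'(y)\mathbf 1[\mathcal G_\rho]$ with $|f|,|f'|\le1$.

By Lemma 5.3(c), the nontrivial characters therefore contribute at most $2^{O(w\log n)}\,2^{-k/4}$. This is at most $2^{-l}$ when $C$ is large. Thus, for every $z$,
$$\Pr[O_R=z,\ \mathcal G]\le2^{-l+\eta'w+1}.$$
Redistributing the mass outside $\mathcal G$ gives a distribution within distance $\varepsilon$ of the output whose gap is at most $\eta'w+1\le\eta\log(n/\varepsilon)+1$. ∎

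## 7 Conclusions and Open Problems

For two-source condensers and three-source extractors, each bit of security costs only $O(\log n)$ bits of entropy. The proof needs the votes to be independent only on average, and this can be achieved with symbols whose length does not grow with the security parameter.

The first open problem is to remove the factor $\log n$. It arises because each output bit involves a constant number of positions in the expansion of $P_\rho$, and naming a position and its symbol takes $\Theta(\log n)$ bits.

The second is to achieve error $2^{-k^{1-o(1)}}$ with a two-source extractor at small entropy. Our polynomials bound each majority from above and lose a factor $2^\eta$ per output bit. That is enough for min-entropy, but not for small statistical distance.
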